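# Diffusion selects the smooth Lifshitz–Slyozov–Wagner profile

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the selection principle for Conlon's diffusive Lifshitz–Slyozov–Wagner (LSW) equation. For every fixed diffusion constant $\varepsilon>0$, and all initial data with a finite stretched-exponential moment, the solution converges at large time to the smooth self-similar LSW solution. The instantaneous coarsening rate also converges. The moment condition is sharp up to the constant in the exponent.

## 1. Introduction and results

The diffusive LSW system of [1] is

$$
\partial_tc=\partial_x^2\big[\varepsilon(1+x/\varepsilon)^{1/3}c\big]+\partial_x\big[\big(1-(x/L(t))^{1/3}\big)c\big],\qquad c(0,t)=0,\qquad \int_0^\infty xc\,dx=1. \tag{1}
$$

Put $N=\int c\,dx$. The constraint amounts to $L^{1/3}=N^{-1}\int x^{1/3}c\,dx$. The mean cluster volume $\Lambda=1/N$ is nondecreasing. Throughout, the initial datum $c_0\ge0$ is integrable and $\int xc_0\,dx=1$. By [1, Theorem 3.1] there is a unique global solution, with $L$ continuous and positive on $[0,\infty)$.

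For $\varepsilon=0$ there is a one-parameter family of compactly supported self-similar solutions. Exactly one is smooth at the right end of its support. It is $-W'(x/t)/(\beta t^2)$, where

$$
W(z)=\frac{e^{-\rho/(1-\rho)}}{(1-\rho)^{5/3}(1+\rho/2)^{4/3}},\qquad \rho=(2z)^{1/3},\quad 0\le z<\tfrac12,
$$

$W=0$ for $z\ge\frac12$, and $\beta=\int_0^{1/2}W\,dz\approx0.167$. Note that $W(0)=1$ and $W'(0)=-1$.

### Previous results

* **Equation (1).** Conlon [1, Theorems 4.1 and 5.1] proved that, at fixed times, solutions converge to solutions of the classical equation as $\varepsilon\to0$. Under a continuity assumption on $c_0$, so does the coarsening rate $\Lambda'(t)$. For large times he obtained a time-averaged upper bound on coarsening [1, Theorem 3.2].
* **The case $\varepsilon=0$.** The large-time behaviour depends sensitively on the data and need not be self-similar (Niethammer and Pego [11]). For suitable classes of data, linear bounds on $\Lambda$ are due to Conlon [2], local stability of the smooth profile to Niethammer and Velázquez [13], and time-averaged stability to Conlon and Niethammer [6]. Conlon and Dabkowski [3] proved global convergence to the non-smooth profiles for subcritical data.
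* **Selection by diffusion.** Velázquez [16], Meerson [9], and Rubinstein and Zaltzman [15] argued formally that diffusion selects the smooth profile. The strongest rigorous result I know is that of Conlon and Dabkowski [4], building on [5]. They proved selection and convergence of the coarsening rate for compactly supported data in the diffusive Carr–Penrose model. That model has affine drift and constant diffusion, so its whole-line Green's function is an explicit Gaussian.

For the LSW equation with a second-order term, Niethammer, Pohl and Velázquez [12] wrote in 2026 that selection is expected, "even though nothing is rigorously proved".

### New results

**Theorem 1.** *Let $\varepsilon>0$ and suppose that*

$$
\int_0^\infty x\exp\big(\tfrac32(x/\varepsilon)^{2/3}\big)\,c_0(x)\,dx<\infty .
$$

*Then, as $t\to\infty$,*

$$
\int_0^\infty(1+z)\,\Big|\,t^2c(tz,t)+\frac{W'(z)}{\beta}\Big|\,dz\to0, \tag{2}
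$$

*and*

$$
\frac{L(t)}t\to\frac4{27},\qquad \frac{d\Lambda}{dt}(t)\to\beta .
$$

**Theorem 2.** *There is an absolute constant $\theta>0$ such that, for every $\varepsilon>0$, (2) fails for some $c_0$ with $\int x\exp(\theta(x/\varepsilon)^{2/3})c_0\,dx<\infty$.*

Theorem 1 covers all compactly supported data, with no smallness or regularity assumption. Together with [1] and [3], it shows that the limits $\varepsilon\to0$ and $t\to\infty$ do not commute. It gives no rate of convergence.

### Method

We compare the solution with a log-concave solution of the same linear equation (§2). Diffusion makes the far tail of that solution locally exponential, uniformly in time (§3). This yields compactness under rescaling (§4). A Liouville theorem for the classical equation (§5) then identifies every limit (§6).

Several ingredients have precedents. Quantile coordinates and normalization by the largest cluster come from [11]. Log-concavity was used for coarsening in [2, 4, 5]. The coordinate in §5 is a variant of one in [6], and comparison at extremal times is in the spirit of the delay-equation approach of [3]. The use of the Schwarzian derivative is the Koebe principle of one-dimensional dynamics [10].

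Replacing $c$ by $\varepsilon^2c(\varepsilon x,\varepsilon t)$, we assume $\varepsilon=1$. Except in §7, the constants in $C$, $\lesssim$ and $\asymp$ may depend on the solution, but not on time.

## 2. The linear equation

Put $D(x)=(1+x)^{1/3}$, $u=L^{-1/3}$ and $v(x,t)=u(t)x^{1/3}-1$. From now on $u$ is the fixed function produced by the given solution. As in [1, §3], $c(\cdot,t)$ is obtained by transporting $c_0$ with the diffusion

$$
dX=v(X,t)\,dt+\sqrt{2D(X)}\,dB,\qquad\text{absorbed at }0 .
$$

For a finite measure $\nu$ on $(0,\infty)$, define its *tail* by

$$
w^\nu(x,t)=\int\mathbb P_{x'}(X_t>x)\,\nu(dx').
$$

We also use the coordinate $y=\frac65((1+x)^{5/6}-1)$, and keep the same letter for a tail in either coordinate. A tail $w$ and its density $\mu=-w_y$ satisfy

$$
w_t=w_{yy}+bw_y,\qquad \mu_t=(\mu_y+b\mu)_y,\qquad \mu(0,t)=0. \tag{3}
$$

Here, with $\vartheta=1+5y/6$,

$$
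b=\frac{1+D'/2-ux^{1/3}}{\sqrt D}=b_0-ub_1,\qquad b_0=\frac1{6\vartheta}+\vartheta^{-1/5},\qquad b_1=(\vartheta^{3/5}-\vartheta^{-3/5})^{1/3}.
$$

By the chain rule, the first three derivatives of $b_0$, and those of $-b_1$, have signs $-,+,-$. Both second derivatives are comparable to powers of $y$ near $0$ and near $\infty$. Hence, with an absolute constant $C$,

$$
b(0,t)>0,\qquad b_y\le-\frac1{6(1+x)},\qquad b_{yy}>0>b_{yyy},\qquad b_{yy}(y/2,t)\le Cb_{yy}(y,t). \tag{4}
$$

We use standard local parabolic theory [8]. Solutions are classical in the interior, and $\mu$ obeys a local $L^1$–$L^\infty$ bound where $b$ is bounded. Near $y=0$, $\mu$ is Hölder continuous in $y$ with every exponent less than one. Thus $b_y\mu$ is bounded and $W^{2,1}_p$ estimates apply. In particular, for bounded $u$,

$$
\|\mu(\cdot,t)\|_{C^{1,1/3}[0,1]}\le C\sup_{[0,2]\times[t-1,t]}\mu. \tag{5}
$$

Itô's formula applied to (3) gives, for $0\le a\le T$,

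$$
w(y,T)=\mathbb E_y\,w(Y_a,T-a),\qquad dY_a=b(Y_a,T-a)\,da+\sqrt2\,dB_a+dK_a, \tag{6}
$$

where the nondecreasing process $K$ reflects $Y$ at $0$. In particular, inequalities between tails are preserved in time.

**Lemma 1 (a Harnack inequality uniform in time).** *Let $\psi(x)=x\exp(\frac32x^{2/3})$ and $h_\alpha(x,t)=\mathbb E_x[X_t^\alpha;X_t>0]$, where $0\le\alpha\le1$. Then $h_\alpha$ is nondecreasing in $x$, and $h_\alpha/\psi$ is nonincreasing in $x$.*

*Proof.* Solutions driven by the same Brownian motion stay ordered, which gives the first assertion.

Let $\hat X$ have the same diffusion coefficient as $X$, and drift $v+2D\psi'/\psi=v+2D(x^{-1}+x^{-1/3})$. It does not explode. It does not reach $0$, because its generator applied to $\log x$ is positive for small $x$. Girsanov's theorem, localized to compact subintervals of $(0,\infty)$, gives

$$
\frac{h_\alpha(x,t)}{\psi(x)}=\mathbb E_x\Big[\frac{\hat X_t^\alpha}{\psi(\hat X_t)}\exp\int_0^tV(\hat X_{t'},t')\,dt'\Big].
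$$

Here, with $d(x)=(1+1/x)^{1/3}$,

$$
V=\frac{D\psi''+v\psi'}\psi=\frac{\frac53d-1}x+\frac{d-1}{x^{1/3}}+u\,(1+x^{-2/3}).
$$

Both $V$ and $x^\alpha/\psi$ decrease in $x$. Ordering the paths of $\hat X$ proves the second assertion. ∎

Call $\nu$ *admissible* if $0<\int(1+\psi)\,d\nu<\infty$. The hypothesis of Theorem 1, assumed through §6, says that $c_0\,dx$ is admissible. By Lemma 1, for all $t\ge0$,

$$
\int\min\Big(1,\frac\psi{\psi(1)}\Big)d\nu\le\frac{\int h_\alpha(x,t)\,\nu(dx)}{h_\alpha(1,t)}\le\int\max\Big(1,\frac\psi{\psi(1)}\Big)d\nu. \tag{7}
$$

So the moments of order $\alpha\in[0,1]$ of any two admissible solutions are comparable, uniformly in time.

**Lemma 2.** *If a tail is log-concave in $y$ at time $0$, it is log-concave in $y$ at all times.*

*Proof.* In (6), replace $b(y,\cdot)$ by the Lipschitz drift $b(y+\eta,\cdot)$. Consider the Euler scheme

$$
Y_{i+1}=\big(Y_i+\Delta\, b(Y_i+\eta,T-i\Delta)+\sqrt{2\Delta}\,\mathcal N_i\big)^+
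$$

with independent standard Gaussians $\mathcal N_i$. For small $\Delta$, the map $y\mapsto y+\Delta b(y+\eta,\cdot)$ is increasing and convex. Thus $Y_i$ is a convex function of $(Y_0,\mathcal N_0,\dots,\mathcal N_{i-1})$. Since $w(\cdot,0)$ is nonincreasing and log-concave, $w(Y_i,0)$ is log-concave in these variables.

Marginals of log-concave functions are log-concave [14], so $\mathbb E\,w(Y_i,0)$ is log-concave in $Y_0$. Let $\Delta\to0$ and then $\eta\to0$. The second limit is justified because $b$ is decreasing, so the paths differ by at most $T\sup|b(\cdot+\eta,\cdot)-b|$. A jump of $w(\cdot,0)$ is harmless, since $Y_T$ has no atoms. ∎

The next lemma is a variant of [1, Lemma 4.1].

**Lemma 3 (small noise).** *Let $\lambda_j\to\infty$, $t_j\ge0$ and $A>0$. Suppose that $u_j(t)=\lambda_j^{1/3}u(t_j+\lambda_jt)$ converges weak-$*$ in $L^\infty(0,A)$ to $U$. For $x\ge0$, let $\Xi(x)$ be the value at time $0$ of the solution of $\dot x=Ux^{1/3}-1$ that equals $x$ at time $A$. Then*

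$$
\mathbb P\big(X_{t_j+\lambda_jA}>\lambda_jx\ \big|\ X_{t_j}=\lambda_jx'\big)\to\begin{cases}1,&x'>\Xi(x),\\0,&x'<\Xi(x).\end{cases}
$$

*The map $\Xi$ is continuous and strictly increasing, and $0<\Xi(0)\le A$.*

*Proof.* The backward equation has a nonincreasing right side, which is positive near $0$ and locally Lipschitz away from $0$. This gives the assertions about $\Xi$.

The rescaled process has drift $u_jx^{1/3}-1$ and diffusion coefficient at most $\lambda_j^{-2/3}(1+x)^{1/3}$. Stop it on leaving a compact subinterval of $(0,\infty)$. Its martingale part tends to zero uniformly in probability, and its drift part is uniformly Lipschitz. Every limit path therefore solves the limiting equation. So the process follows the deterministic trajectory as long as that trajectory is positive.

Near $0$ the drift is at most $-\frac12$. Hence, after reaching a small level $\eta$, the process is absorbed within time $3\eta$ with probability tending to one. Together with monotonicity in $x'$, these facts prove the lemma. ∎

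By monotonicity, the convergence is uniform for $x'$ away from $\Xi(x)$. Thus, if uniformly bounded rescaled tails converge to $\omega$ at time $0$, then at time $A$ they converge to $\omega(\Xi(x))$ whenever $\omega$ is continuous at $\Xi(x)$.

### The reference solution

Let $\tilde w$ be the tail with $\tilde w(y,0)=e^{-y}$. Its initial measure is admissible. By Lemma 2, $S=-\log\tilde w$ is convex in $y$. The function $\tilde\sigma(t)=S(0,t)$ is nonnegative and nondecreasing.

For $s>\tilde\sigma(t)$, let $\tilde y(s,t)$ be the unique point where $S=s$, and let $\tilde x(s,t)$ be its $x$-coordinate. Convexity of $S$ and the inequality $d\log x/d\log y\le\frac65$ give

$$
\tilde x(\tilde\sigma+1,t)\le\tilde x(\tilde\sigma+r,t)\le r^{6/5}\,\tilde x(\tilde\sigma+1,t)\qquad(r\ge1). \tag{8}
$$

The moment of order $\alpha$ of the reference solution is therefore comparable to $e^{-\tilde\sigma}\tilde x(\tilde\sigma+1,t)^\alpha$. Applying (7) with $\alpha=0,\frac13,1$, we obtain

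$$
L(t)\asymp\Lambda(t)\asymp e^{\tilde\sigma(t)}\asymp\tilde x(\tilde\sigma(t)+1,t). \tag{9}
$$

## 3. The far tail is locally exponential

**Lemma 4.** *Let $\hat w$ be a tail whose initial measure has bounded support. Suppose that $r_j=S(y_j,T_j)-\tilde\sigma(T_j)\to\infty$, and put $k_j=S_y(y_j,T_j)$. Then, along a subsequence, there is $\alpha\ge0$ such that for all $z\in\mathbb R$*

$$
\frac{\tilde w(y_j+z/k_j,T_j)}{\tilde w(y_j,T_j)}\to e^{-z},\qquad\frac{\hat w(y_j+z/k_j,T_j)}{\tilde w(y_j,T_j)}\to\alpha e^{-z}.
$$

*Proof.* By convexity, $k_jy_j\ge r_j\to\infty$ and the first quotient is at most $e^{-z}$. Also $\hat w\le C\tilde w$. By Helly's theorem we may assume that the two quotients converge pointwise to nonincreasing functions $F$ and $G$, with

$$
F(0)=1,\qquad F(z)\le e^{-z},\qquad G\le CF. \tag{10}
$$

We suppress the index $j$. For $0\le a\le T$, define a moving frame by

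$$
\bar y'=b(\bar y,T-a),\quad\bar y(0)=y_j,\qquad\ell'=b_y(\bar y,T-a)\,\ell,\quad\ell(0)=1/k_j .
$$

By (4), $\bar y>0$. For $z\ge-\bar y/\ell$ put

$$
f_a(z)=\frac{\tilde w(\bar y+\ell z,T-a)}{\tilde w(y_j,T)},
$$

and define $g_a$ in the same way, with $\hat w$ in the numerator. Introduce two clocks, measuring diffusion and nonlinearity:

$$
d(a)=\int_0^a\ell^{-2}\,da',\qquad n(a)=\int_0^ab_{yy}(\bar y,T-a')\,\ell\,da'.
$$

The process $Z=(Y-\bar y)/\ell$ satisfies

$$
dZ=\frac{b(\bar y+\ell Z)-b(\bar y)-b_y(\bar y)\ell Z}\ell\,da+dM+\frac{dK}\ell, \tag{11}
$$

where $M$ is a Gaussian martingale of variance $2d(a)$. The drift is nonnegative. By (6), $f_0(z)=\mathbb E_zf_a(Z_a)$, and likewise for $g$.

Fix $d_0>0$. Let $[0,a_*]$ be the largest initial subinterval of $[0,T]$ on which

$$
d(a)\le d_0\qquad\text{and}\qquad\max_{z\le0}e^{3z}f_a(z)\le4. \tag{12}
$$

The maximum is continuous in $a$ and equals $1$ at $a=0$. The time $a_*$ is deterministic. For $a\le a_*$ we have $f_a(z)\le4e^{3z^-}$, where $z^-=\max(-z,0)$.

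*Step 1: the boundary and the nonlinearity are negligible.* Since $\tilde\sigma$ is nondecreasing,

$$
e^{r_j}\le f_a(-\bar y/\ell)\le4e^{3\bar y/\ell}.
$$

Hence $\bar y/\ell\to\infty$, uniformly on $[0,a_*]$.

Let $M^*=\max_{[0,a_*]}|M|$ and $V=Z-M+M^*\ge Z$. Because $b_{yy}$ is decreasing, (11) gives

$$
dV\ge\tfrac12(Z^-)^2\,dn\ge\tfrac12(V^-)^2\,dn .
$$

Integrating this Riccati inequality gives $V_{a_*}\ge-2/n(a_*)$, whatever the starting point. Thus $Z_{a_*}\ge-2/n(a_*)-2M^*$. Starting from $Y_0=0$, we find

$$
e^{r_j}=\mathbb Ef_{a_*}(Z_{a_*})\le4e^{6/n(a_*)}\,\mathbb Ee^{6M^*}\le C(d_0)\,e^{6/n(a_*)} .
$$

Therefore $n(a_*)\to0$.

*Step 2: passage to the heat equation.* Fix $Z_0=z$ and $A>|z|$. For large $j$, we have $Y\ge\bar y/2$ until $|Z|$ reaches $A$. Until then there is no reflection, and by (4) the total drift is at most $CA^2n(a_*)$. Since $M^*$ is tight, it follows that $Z_{a_*}-z-M_{a_*}\to0$ in probability. Moreover $Z\ge z+M$, so the variables $f_{a_*}(Z_{a_*})$ and $g_{a_*}(Z_{a_*})$ are uniformly integrable.

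Pass to a further subsequence along which $d(a_*)\to d_1\le d_0$, and $f_{a_*}\to f$, $g_{a_*}\to g$ pointwise. Then, outside a countable set of $z$,

$$
F(z)=\mathbb Ef\big(z+\sqrt{2d_1}\,\mathcal N\big),\qquad G(z)=\mathbb Eg\big(z+\sqrt{2d_1}\,\mathcal N\big), \tag{13}
$$

where $\mathcal N$ is a standard Gaussian. By monotonicity, each identity holds everywhere if its right side is continuous.

*Step 3: the second constraint in (12) is not attained.* Since $f$ is nonincreasing, (10) and (13) imply that $f(z)\le2e^{-z}$ and that $f>0$ near $-\infty$. There is consequently $z_0<0$ with $0<f(z_0-1)<e^2f(z_0)$.

For large $j$ the same inequality holds for $f_{a_*}$, and $f_{a_*}(z)\le3e^{-z}$ on $[z_0-1,0]$. Log-concavity gives

$$
f_{a_*}(z)\le f_{a_*}(z_0-1)\,e^{2(z_0-1-z)}\qquad(z\le z_0-1).
$$

So the maximum in (12) is at most $3$ at $a_*$. Hence $d(a_*)=d_0$ or $a_*=T$. We may assume that the same alternative holds for all $j$.

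*Step 4: conclusion.* Suppose first that $d(a_*)=d_0$. By (13), $e^{z^2/(4d_0)}F$ and $e^{z^2/(4d_0)}G$ are Laplace transforms of nonnegative measures. Each is therefore log-convex or identically zero.

Suppose instead that $a_*=T$. Then $f_{a_*}(z)=e^{-\bar y-\ell z}/\tilde w(y_j,T)$ is an exponential, and hence so are $f$ and $F$. Also, (12) and $\tilde w(y_j,T)\le e^{-r_j}$ force $\bar y+\ell z\to\infty$ for each $z$. Thus $g=G=0$, and the conclusion of the first case holds again.

The functions $F$ and $G$ do not depend on $d_0$. Letting $d_0\to\infty$ shows that $e^zF$ and $e^zG$ are convex on $\mathbb R$. By (10) they are bounded, hence constant. ∎

We record two consequences. Put $\phi(s,t)=e^s\hat w(\tilde y(s,t),t)$. The limits in Lemma 4 are locally uniform, by monotonicity. Hence, for each fixed $h\in\mathbb R$, as $s-\tilde\sigma(t)\to\infty$ and uniformly in $t$,

$$
\frac{\tilde y(s+h,t)-\tilde y(s,t)}{\tilde y(s+1,t)-\tilde y(s,t)}\to h,\qquad\phi(s+h,t)-\phi(s,t)\to0. \tag{14}
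$$

Next, log-concavity allows us to differentiate the first limit in Lemma 4. So there is $r_0\ge1$ such that $\tilde\mu=-\tilde w_y$ satisfies $\tilde\mu(y-1/S_y,t)\ge2\tilde\mu(y,t)$ whenever $S-\tilde\sigma\ge r_0$. Therefore

$$
m(t):=\max_y\tilde\mu(y,t)\quad\text{is attained, and only where }S-\tilde\sigma\le r_0. \tag{15}
$$

## 4. A priori bounds

**Proposition 5.** *For $t\ge1$, we have $\Lambda(t)\asymp t$ and $m(t)\asymp t^{-11/6}$.*

*Proof.* Put $Q=m\Lambda^{11/6}$. Since $y\le\frac65x^{5/6}$, (9) gives

$$
m\ge\frac{(1-e^{-1})e^{-\tilde\sigma}}{\tilde y(\tilde\sigma+1,t)}\gtrsim\Lambda^{-11/6}.
$$

Thus $Q\gtrsim1$.

By (8), (9) and (15), maximum points of $\tilde\mu$ lie in $0<x\le C\Lambda$. At such points (3) gives $\tilde\mu_t\le b_y\tilde\mu$. Using (4) and $\Lambda\ge\Lambda(0)$, we obtain $\delta_0>0$ such that

$$
m(t')\le m(t)\exp\Big(-\delta_0\int_t^{t'}\frac{da}{\Lambda(a)}\Big)\qquad(0<t\le t'). \tag{16}
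$$

Together with $Q\gtrsim1$, this implies $\Lambda\to\infty$.

Since $u\asymp\Lambda^{-1/3}$ and $\Lambda$ is nondecreasing, Lemma 3 now applies along a subsequence of any sequence $t_j\to\infty$, with $\lambda_j=\Lambda(t_j)$.

*Upper bound on $\Lambda$.* Choose $\delta>0$ with $\tilde x(\tilde\sigma+1,t)\ge2\delta\Lambda(t)$. The reference clusters above $\tilde x(\tilde\sigma+1,t)$ form a fraction $1/e$ of the total. By Lemma 3, they survive for time $\delta\Lambda(t)$ with probability tending to one. Hence $\Lambda(t+\delta\Lambda(t))\le C\Lambda(t)$ for large $t$.

Along the sequence $t_{i+1}=t_i+\delta\Lambda(t_i)$ we then have $\Lambda(t_{i+1})\le C^2(t_i-t_{i-1})/\delta$. It follows that

$$
\Lambda(t')\lesssim\Lambda(t)+t'-t\qquad(t'\ge t,\ t\text{ large}). \tag{17}
$$

*Upper bound on $Q$.* We claim that there is $C_0$, independent of $A>0$, with the following property. If $t_j\to\infty$, $Q(t_j)\to\infty$ and $t_j'=t_j+A\lambda_j$, then $\Lambda(t_j')\le C_0\lambda_j$ for large $j$.

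It suffices to argue along subsequences. By (8) and (9), we may assume that

$$
\lambda_j^{-1}\tilde x(\tilde\sigma(t_j)+r_0,t_j)\to x^\sharp\in(0,\infty).
$$

By (15) and convexity, $S_y\ge me^{\tilde\sigma}$ at this quantile. So $\lambda_j^{5/6}S_y\to\infty$ there. In the $x$-coordinate, the functions $e^{\tilde\sigma(t_j)}\tilde w(\lambda_jx,t_j)$ therefore tend to $0$ for $x>x^\sharp$. For $x<x^\sharp$ they are eventually at least $e^{-r_0}$.

If $\Xi(0)\ge x^\sharp$, Lemma 3 gives $e^{\tilde\sigma(t_j)}\tilde w(\lambda_jx,t_j')\to0$ for every $x>0$. For small $x$ this contradicts (9) and (17). Thus $\Xi(0)<x^\sharp$, and Lemma 3 gives

$$
\liminf_j e^{\tilde\sigma(t_j)-\tilde\sigma(t_j')}\ge e^{-r_0}.
$$

The claim follows from (9).

Now fix $A$ with $C_0^{11/6}e^{-\delta_0A/C_0}\le1$. By the claim and (16),

$$
Q(t+A\Lambda(t))\le Q(t)
$$

whenever $t$ and $Q(t)$ are both large. By (16) and (17), we also have $Q\le C(A)Q(t)$ on $[t,t+A\Lambda(t)]$ for all large $t$. Iterating these two inequalities shows that $Q$ is bounded on $[1,\infty)$.

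*Lower bound on $\Lambda$.* Since $Q\asymp1$, (16) gives

$$
\Lambda(a)\lesssim\Lambda(t)\exp\Big(-\frac{6\delta_0}{11}\int_a^t\frac{da'}{\Lambda(a')}\Big)\qquad(1\le a\le t).
$$

Divide by $\Lambda(a)$ and integrate over $a\in[1,t]$. This gives $t-1\lesssim\Lambda(t)$. ∎

## 5. A Liouville theorem for the classical equation

In this section $x(s,t)$ represents the volume at which the tail of a classical LSW solution equals $e^{-s}$.

**Proposition 6.** *Let $U>0$ and $\sigma$ be continuous functions on $(0,\infty)$, with $\sigma$ nondecreasing. For $s\ge\sigma(t)$, let $x(s,t)$ be continuous and strictly increasing in $s$, with $x(\sigma(t),t)=0$. Write $r=s-\sigma(t)$ and $R=x^{2/3}$. Assume:*

1. *$\partial_tx=Ux^{1/3}-1$ for $r>0$, and $U^{-1}=\int_0^\infty x^{1/3}e^{-r}\,dr$.*
2. *$|\sigma(t)-\log t|\le C$, $U\lesssim t^{-1/3}$ and $x\lesssim t(1+r)^{6/5}$. Also $x|_{r=1}\gtrsim t$ and $x|_{r=2}-x|_{r=1}\gtrsim t$.*
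3. *For every $s\in\mathbb R$,*
$$
\lim_{t\downarrow0}\frac{R(s,t)-R(0,t)}{R(1,t)-R(0,t)}=s .
$$

*Then $U(t)^{-3}=4t/27$ and $e^{-r}=W(x/t)$.*

*Proof.*

*Step 1: coordinates.* We have

$$
\partial_tR=\tfrac23\big(U-R^{-1/2}\big). \tag{18}
$$

By hypothesis 2, $R(s,t)\to0$ as $t\downarrow0$ for each $s$. Integrating (18) gives $x(s,t)\lesssim t$, uniformly in $s$. So $x_*(t)=\lim_{s\to\infty}x(s,t)$ satisfies $x_*\asymp t$ and $dx_*/dt=\kappa-1$, where $\kappa=Ux_*^{1/3}$. Put

$$
\tau=\int_1^t\frac{dt'}{x_*(t')}\in\mathbb R,\qquad\rho=(x/x_*)^{1/3},\qquad\zeta=-\log(1-\rho^2).
$$

A dot now denotes $\partial_\tau$ at fixed $s$. Direct computation gives

$$
\dot\zeta=\tfrac23\kappa-1-H(\zeta),\qquad H=\frac{(1-\rho)(2+\rho)}{3\rho(1+\rho)},\qquad\frac1\kappa=\int_0^1e^{-r}\,d\rho. \tag{19}
$$

We need two properties of $H$. First,

$$
e^\zeta H=\frac{2+\rho}{3\rho(1+\rho)^2}
$$

decreases to $\frac14$ as $\zeta\to\infty$. Second, $-H'/H=1+G$, where

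$$
G(\zeta)=\frac{1-\rho^2}\rho\Big(\frac1{\rho(2+\rho)}+\frac1{1+\rho}\Big)
$$

is positive and decreasing. Hypothesis 2 also gives

$$
r(s,\tau-a)\asymp r(s,\tau)+a\qquad\text{if }r(s,\tau)\ge1,\ a\ge0. \tag{20}
$$

*Step 2: the Schwarzian derivative.* Fix $t$. For small $t_0$, let $\Psi_{t_0}(s)$ be the value at time $t$ of the solution of (18) that equals

$$
R(0,t_0)+s\,\big(R(1,t_0)-R(0,t_0)\big)
$$

at time $t_0$. By hypothesis 3 and ordering of trajectories, $\Psi_{t_0}$ is eventually defined on any given half-line $[\sigma(t)+\eta,\infty)$ with $\eta>0$. On that half-line it converges pointwise to $R(\cdot,t)$ as $t_0\downarrow0$.

The Schwarzian derivative of an increasing function $f$ is

$$
\mathcal Sf=-2(f')^{1/2}\big((f')^{-1/2}\big)''.
$$

Under a flow $\partial_tf=V(f,t)$ it obeys $\partial_t\mathcal Sf=V'''(f,t)(f')^2$. For (18), $V'''=\frac54R^{-7/2}>0$. Since the initial map is affine, $(\Psi_{t_0}')^{-1/2}$ is concave.

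A positive concave function on $(s_0,\infty)$ is nondecreasing, and its quotient by $s-s_0$ is nonincreasing. The increments of $\Psi_{t_0}$ have finite positive limits. Hence the functions $(\Psi_{t_0}')^{-1/2}$ are locally bounded above and away from zero, and a subsequence converges locally uniformly. So $R$ is $C^1$ in $s$, and $R_s^{-1/2}$ is positive and concave on $r>0$.

The function $e^\zeta$ is a Möbius transform of $R$, and Möbius transformations preserve $\mathcal S$. Thus $P^{-1/2}$ is also positive and concave, where $P=\partial_se^\zeta$. Consequently,

$$
R_s\text{ and }P\text{ are nonincreasing in }s,\qquad r^2R_s\text{ and }r^2P\text{ are nondecreasing in }s. \tag{21}
$$

*Step 3: $P$ has a positive limit as $s\to\infty$.* Put $p=\zeta_s=e^{-\zeta}P$. By (19),

$$
\frac{\dot p}p=(1+G)H,\qquad\frac{\dot P}P=\tfrac23\kappa-1+GH. \tag{22}
$$

In this step we take $r\ge1$. Hypothesis 2 gives $\rho\gtrsim1$ and $\rho^2|_{r=2}-\rho^2|_{r=1}\gtrsim1$. With (21), these imply

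$$
e^{-\zeta}p=\partial_s(\rho^2)\gtrsim r^{-2},\qquad p\le P\le e^\zeta|_{r=1}\le C .
$$

Hence $\dot p\ge\frac14e^{-\zeta}p\gtrsim r^{-2}$. Integrating over the whole past and using (20), we get $p\ge\delta/r$ for some $\delta>0$. Thus $\zeta\ge\delta\log r$ and $G\lesssim e^{-\zeta}\le r^{-\delta}$.

Along a fixed trajectory, (22) now gives

$$
I(a):=\int_{\tau-a}^\tau H\,d\tau'\le\log\frac{p(s,\tau)}{p(s,\tau-a)}\le C+\log(r+a).
$$

An integration by parts yields

$$
\int_{-\infty}^\tau GH\,d\tau'\lesssim\int_0^\infty(r+a)^{-\delta}\,dI(a)\lesssim r^{-\delta/2}. \tag{23}
$$

Fix $s'>s$. By (21), $P(s,\tau')/P(s',\tau')\to1$ as $\tau'\to-\infty$. So (21), (22) and (23) imply

$$
0\le\log\frac{P(s,\tau)}{P(s',\tau)}\le Cr^{-\delta/2}.
$$

Therefore $E(\tau)=\lim_{s\to\infty}\log P(s,\tau)$ exists, and

$$
0\le\log P-E\le Cr^{-\delta/2}. \tag{24}
$$

Since $P\asymp1$ at $r=1$, the function $E$ is bounded on $\mathbb R$. Letting $s\to\infty$ in the integrated form of (22) shows that $E\in C^1$ and

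$$
\dot E=\tfrac23\kappa-1. \tag{25}
$$

*Step 4: a maximum principle for $E$.* Define

$$
\xi(\zeta)=\int_0^\zeta\frac{d\zeta'}{H(\zeta')}=\int_0^\rho\frac{6q^2\,dq}{(1-q)^2(2+q)},
$$

and set $\xi=0$ for negative arguments. Then $e^{-\xi/2}=W(\rho^3/2)$. Moreover

$$
\frac d{d\rho}\Big[(2-3\rho+\rho^3)e^{-\xi/2}\Big]=-3e^{-\xi/2},\qquad\text{so}\qquad\int_0^1e^{-\xi/2}\,d\rho=\frac23. \tag{26}
$$

Let $E_+=\sup E$ and $E_-=\inf E$. Put $\Delta_\pm(\tau)=E_\pm-E(\tau)$ and $\gamma_\pm=\frac14e^{-E_\pm}$. Then $\Delta_-\le0\le\Delta_+$ and $\gamma_+\le\gamma_-$.

By (19) and (25), $\partial_\tau(\zeta+\Delta_\pm)=-H(\zeta)$. Thus, if $\zeta+\Delta_\pm$ is positive at some time, it is positive at all earlier times. At such points put

$$
\Gamma_\pm=\frac{H(\zeta+\Delta_\pm)}p .
$$

By (22),

$$
\partial_\tau\log\Gamma_\pm=H(\zeta)\,\big[G(\zeta+\Delta_\pm)-G(\zeta)\big].
$$

Since $G$ decreases, $\Gamma_+$ is nonincreasing in time and $\Gamma_-$ is nondecreasing. As $\tau\to-\infty$ we have $r\to\infty$ and $\zeta\to\infty$, so (24) and $e^\zeta H\to\frac14$ give $\Gamma_\pm\to\gamma_\pm$. Hence $\Gamma_+\le\gamma_+$ and $\Gamma_-\ge\gamma_-$. Integrating $dr/d\zeta=1/p$, we obtain

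$$
\gamma_-\,\xi(\zeta+\Delta_-)\le r\le\gamma_+\,\xi(\zeta+\Delta_+). \tag{27}
$$

Because $E$ is bounded and $C^1$, there are times $\tau_n$ with $E(\tau_n)\to E_+$ and $\dot E(\tau_n)\to0$. Along them $\Delta_+\to0$ and $\kappa\to\frac32$. By (19) and (27),

$$
\frac23\ge\int_0^1e^{-\gamma_+\xi}\,d\rho .
$$

Comparison with (26) gives $\gamma_+\ge\frac12$. The same argument at the infimum gives $\gamma_-\le\frac12$.

Thus $\gamma_+=\gamma_-=\frac12$, so $E$ is constant and $\kappa=\frac32$. It follows that $x_*=t/2$ and $U^{-3}=x_*/\kappa^3=4t/27$. Finally, (27) gives $r=\xi/2$. ∎

## 6. Proof of Theorem 1

### 6.1. Convergence of tails

Let $\lambda_j\to\infty$. For any tail, put $w_j(x,t)=\lambda_jw(\lambda_jx,\lambda_jt)$. By (9) and Proposition 5,

$$
u_j(t)=\lambda_j^{1/3}u(\lambda_jt)\asymp t^{-1/3}\qquad(t\ge1/\lambda_j).
$$

Pass to a subsequence along which $u_j\to U$ weak-$*$ on compact subsets of $(0,\infty)$.

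By Proposition 5, $\tilde w_j(\cdot,t)$ has Lipschitz constant at most $Ct^{-11/6}$ in the variable $\lambda_j^{-5/6}y(\lambda_jx)$. This variable converges uniformly to $\frac65x^{5/6}$. Extract limits at the times $t=1/n$ and apply Lemma 3. We obtain

$$
\tilde w_j(x,t)\to\omega(x,t)\qquad(x\ge0,\ t>0).
$$

The function $\omega$ is continuous and is constant along trajectories of $dx/dt=Ux^{1/3}-1$. It is log-concave as a function of $x^{5/6}$. By (8) and (9), it tends to zero as $x\to\infty$, and $\omega(0,t)\asymp1/t$.

Put $\sigma(t)=-\log\omega(0,t)$. For $s>\sigma(t)$, log-concavity gives a unique $x(s,t)$ with $\omega(x(s,t),t)=e^{-s}$. Uniqueness also holds for $s=\sigma(t)$, as one sees by flowing the level set back to a time $t'$ with $\sigma(t')<s$. For $s>\sigma(t)$,

$$
\lambda_j^{-1}\tilde x(s+\log\lambda_j,\lambda_jt)\to x(s,t),\qquad\tilde\sigma(\lambda_jt)-\log\lambda_j\to\sigma(t).
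$$

Hypothesis 2 of Proposition 6 follows from (8), (9) and the Lipschitz bound. The first limit in (14) gives hypothesis 3 with $x^{5/6}$ in place of $R$. Since $x^{5/6}$ is concave in $s$ and $\sigma(t)\to-\infty$, we have $x(s,t)/x(0,t)\to1$ as $t\downarrow0$. So the exponent $5/6$ may be replaced by $2/3$.

It remains to verify the formula for $U$ in hypothesis 1. We claim that for every admissible $\nu$ there is $\alpha_\nu>0$ such that, along a further subsequence,

$$
w^\nu_j(\cdot,t)\to\alpha_\nu\,\omega(\cdot,t)\quad\text{pointwise on }[0,\infty)\text{ and in }L^1,\text{ for every }t>0. \tag{28}
$$

Suppose first that $\nu$ has bounded support. Take Helly limits $\omega^\nu(\cdot,1/n)$ at the times $1/n$. Outside a countable set of $s$, the number

$$
e^s\,\omega^\nu\big(x(s,1/n),1/n\big)
$$

equals $\lim_j\phi(s+\log\lambda_j,\lambda_j/n)$, where $\phi$ is formed with $\hat w=w^\nu$. By Lemma 3 it is also independent of $n$, as long as $s>\sigma(1/n)$. Letting $n\to\infty$ and using the second limit in (14), we see that it is independent of $s$.

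Monotonicity and Lemma 3 now give the pointwise convergence in (28). Convergence in $L^1$ follows from $w^\nu\le C\tilde w$ and (8). Positivity of $\alpha_\nu$ follows from (7).

For general admissible $\nu$, apply (7) with $\alpha=0$ and $\alpha=1$. For $n\ge1$, the part of $\nu$ in $(n,\infty)$ contributes at most $C(t)\int_n^\infty\psi\,d\nu$ to $w_j^\nu(\cdot,t)$, both in $L^\infty$ and in $L^1$. Truncation and a diagonal argument prove (28).

Apply (28) to $\nu=c_0\,dx$. The nonlinear constraint reads

$$
\frac1{u_j(t)}=\frac1{w^\nu_j(0,t)}\int_0^\infty\tfrac13x^{-2/3}w^\nu_j(x,t)\,dx .
$$

Hence $u_j\to U$ pointwise, where $U$ is continuous and satisfies hypothesis 1.

Proposition 6 gives $\omega(x,t)=\omega(0,t)W(x/t)$ and $U^{-3}=4t/27$. Conservation of mass gives $\alpha_\nu\omega(0,t)=1/(\beta t)$ for $\nu=c_0\,dx$. The sequence $\lambda_j$ was arbitrary, so

$$
\frac{L(t)}t\to\frac4{27},\qquad tN(t)\to\frac1\beta,\qquad\frac{w^\nu(tz,t)}{w^\nu(0,t)}\to W(z)\quad\text{for every admissible }\nu. \tag{29}
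$$

### 6.2. Convergence of densities

Let $q^\nu_t(z)=-t\,w^\nu_x(tz,t)/w^\nu(0,t)$. By Lemma 2, the tail of the point mass $\delta_1$ is log-concave in $y$. We may therefore differentiate its limit in (29). This gives $q_t^{\delta_1}\to-W'$ locally uniformly on $(0,\frac12)$.

The transition density of $X$ satisfies the Karlin–McGregor inequality [7]:

$$
p_t(x_1',x_1)\,p_t(x_2',x_2)\ge p_t(x_1',x_2)\,p_t(x_2',x_1)\qquad(x_1'<x_2',\ x_1<x_2).
$$

Its proof, which exchanges two independent paths at their first meeting, applies equally to time-dependent coefficients.

It follows that $q^\nu_t/q_t^{\delta_1}$ is monotone in $z$ if $\nu$ is carried by $(0,1]$ or by $[1,\infty)$. For admissible $\nu$, (29) shows that the averages of this ratio, with weight $q_t^{\delta_1}$, tend to $1$ on every compact subinterval of $(0,\frac12)$. By monotonicity, the ratio tends to $1$ locally uniformly. Splitting $c_0$ at $x=1$, we conclude that

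$$
t^2c(tz,t)\to-W'(z)/\beta\qquad\text{locally uniformly on }(0,\tfrac12). \tag{30}
$$

The integral of the left side over $(0,\infty)$ against $1+z$ is $tN+1$. This converges to $1/\beta+1$, the corresponding integral of the right side. Fatou's lemma and Scheffé's lemma now give (2).

### 6.3. The coarsening rate

Let $\mu=\sqrt D\,c$ be the density in the $y$-coordinate. By (3), $\Lambda'=\mu_y(0,t)/N^2$. So it suffices to show that $T^2\mu_y(0,T)\to1/\beta$.

Fix a small $\delta>0$. For large $T$, consider the rectangle

$$
0\le y\le y_T:=y(\delta^2T),\qquad(1-\delta)T\le t\le T .
$$

Put $b^+=b_0$ and $b^-=b_0-2T^{-1/3}b_1$. By (29), $u\le2T^{-1/3}$ on the rectangle, so

$$
b^+\ge b\ge b^-\ge(1-2\delta^{2/3})\,b_0\ge2q,\qquad q:=\tfrac14(\delta^2T)^{-1/6}.
$$

Let $\chi_\pm$ solve $\chi_\pm'+b^\pm\chi_\pm=1$ with $\chi_\pm(0)=0$. Because $b^\pm$ decreases, $\chi_\pm''+b^\pm\chi_\pm'\ge0$, and so $\chi_\pm'>0$. Hence $\chi_+\le\chi_-\le1/b^-$ on $[0,y_T]$. By l'Hôpital's rule, $b_0\chi_+\to1$ as $y\to\infty$.

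Since $b_1\chi_\pm$ increases,

$$
(\chi_+'+b\chi_+)_y=-u\,(b_1\chi_+)'\le0,\qquad(\chi_-'+b\chi_-)_y=(2T^{-1/3}-u)(b_1\chi_-)'\ge0 .
$$

Thus $\chi_+$ is a supersolution, and $\chi_-$ a subsolution, of the equation for $\mu$. Since $b\ge2q$ and $b_y\le0$, another supersolution is

$$
\mathcal E=\exp\big(q(y_T-y)-q^2(t-(1-\delta)T)\big).
$$

It is at least $1$ on the bottom of the rectangle. On the top,

$$
\mathcal E\le\exp\Big[(\delta^2T)^{2/3}\Big(\frac3{10}-\frac1{16\delta}\Big)\Big]=o(T^{-2}).
$$

On the bottom, $\mu\le C$ by the local $L^1$–$L^\infty$ estimate. On the right side, we use $b_0\mu=(1+D'/2)c$, the limit (30), and $W'(0)=-1$. These facts show that, for large $T$,

$$
(\beta^{-1}-\eta)\chi_--CT^2\mathcal E\le T^2\mu\le(\beta^{-1}+\eta)\chi_++CT^2\mathcal E
$$

on the parabolic boundary, where $\eta=\eta(\delta)\to0$ as $\delta\to0$. Since $b_y\le0$, the maximum principle extends these inequalities to the rectangle.

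Letting $T\to\infty$ and then $\delta\to0$, we get $T^2\mu(\cdot,T)\to\chi_+/\beta$ locally uniformly on $[0,\infty)$. By (5), the convergence holds in $C^1[0,1]$. Since $\chi_+'(0)=1$, Theorem 1 follows. ∎

## 7. Proof of Theorem 2

Let $\lambda_n=10^n$ and $a_n=\exp(-2\theta\lambda_n^{2/3})$. Let $c_0$ be the multiple of

$$
\sum_{n\ge1}a_n\mathbf 1_{[\lambda_n,\lambda_n+1]}
$$

with first moment one. Then $\int xe^{\theta x^{2/3}}c_0\,dx<\infty$.

Suppose that (2) holds. Then $N\to0$ and $t^{1/3}u(t)\to u_*:=3\cdot2^{-2/3}$. Write $\lambda=\lambda_n$. In this section all constants are absolute, provided $n$ is sufficiently large depending on the solution.

Let $\Phi_t(x)$ be the flow of $v$, considered until it reaches $0$, and let $x\le2\lambda$. The inequality $\partial_t\Phi^{2/3}\le\frac23u$ gives $\Phi_t(x)\le C(\lambda+t)$. The ratio $z=\Phi_t/t$ obeys

$$
t\,\frac{dz}{dt}=t^{1/3}u\,z^{1/3}-1-z,
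$$

and $u_*z^{1/3}<1+z$ for $z\ne\frac12$. Hence $z\le\frac35$ for $t\ge C\lambda$. For those times, $v_x(\Phi_t,t)\ge5/(6t)$.

Consequently, if $\ell(0)\ge\lambda/4$ and $\ell'\ge v_x(\Phi_t(x),t)\,\ell$, then over the lifetime of the trajectory

$$
\ell(t)\gtrsim\lambda(1+t/\lambda)^{5/6},\qquad\int\frac{2D(\Phi_t(x))}{\ell(t)^2}\,dt\lesssim\lambda^{-2/3}. \tag{31}
$$

Let $T_n\in[\lambda/2,\infty]$ be the lifetime of $\bar x(t)=\Phi_t(\lambda/2)$.

*Clusters starting below $\lambda/4$.* Let $\ell'=v_x(\bar x,t)\ell$ with $\ell(0)=\lambda/4$. Consider $Z=(X-\bar x)/\ell$, stopped when $X$ is absorbed or meets $\bar x$. It starts at or below $-1$. Its drift is nonpositive, because $v$ is concave. By (31), its quadratic variation is at most $C\lambda^{-2/3}$.

The exponential martingale inequality shows that $X$ meets $\bar x$ before absorption with probability at most $\exp(-c_1\lambda^{2/3})$, for an absolute constant $c_1>0$. If $T_n<\infty$, this bounds the probability that $X$ is alive at time $T_n$.

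*Clusters starting in $[\lambda,\lambda+1]$.* Put $x_\pm(t)=\Phi_t((1\pm\frac14)\lambda)$. By the same argument, the probability that $X$ meets $x_+$ tends to zero.

Next take $\ell=x_+-x_-$, which satisfies $\ell'\ge v_x(x_+,t)\ell$. The process $(X-x_-)/\ell$ starts at or above $\frac12$. By concavity of $v$, it has nonnegative drift while it lies in $[0,1]$. By (31), its probability of leaving this interval through $0$ tends to zero.

Thus $x_-<X<x_+$ up to time $T_n$, with probability tending to one. Since $N\to0$, it follows that $T_n<\infty$ for large $n$. The map $\Phi_{T_n}$ is concave on $[\lambda/2,\infty)$ and vanishes at $\lambda/2$. Hence

$$
x_+(T_n)\le3x_-(T_n).
$$

Choose $\theta<c_1/2$. At time $T_n$, the earlier blocks contribute $O(e^{-c_1\lambda^{2/3}})=o(a_n)$ surviving clusters. The later blocks contribute $O(\sum_{k>n}a_k)=o(a_n)$. So a fraction tending to one of all surviving clusters lies in $[x_-(T_n),3x_-(T_n)]$.

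But $T_n\to\infty$ and $\sup_{z\ge0}\big(W(z)-W(3z)\big)<1$. This contradicts (2). ∎
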